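\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm, right=3cm, top=3cm, bottom=3cm]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\bfa}{\mathbf{a}}
\newcommand{\bfc}{\mathbf{c}}
\newcommand{\bfH}{\mathbf{H}}
\newcommand{\sbim}{{\mathbb{S}Bim}}
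\newcommand{\eid}{{id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\per}{per}

\title{The asymptotic Hecke category is unitary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
To every two-sided cell of a Coxeter group, Lusztig attached a semisimple monoidal category built from Soergel bimodules. For finite and affine Weyl groups these categories are described by compact groups, but in general there is no such description. We prove that they are unitary for every Coxeter group of finite rank.

We then compute the two basic invariants of their simple objects. The dimension is given by a closed formula in terms of Kazhdan--Lusztig polynomials and the reflection representation. The Frobenius--Schur indicator of an involution $x$ is $(-1)^{\ell(x)-\bfa(x)}$. As a consequence, certain explicit ratios formed from Kazhdan--Lusztig polynomials are indices of subfactors, and obey the restriction found by Jones.
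\end{abstract}

\section*{Introduction}

Let $(W,S)$ be a Coxeter system of finite rank, acting on a real vector space $V$ by reflections, and let $R=\Sym(V)$. The indecomposable Soergel bimodules $B_x$, for $x\in W$, categorify the Kazhdan--Lusztig basis. Fix a two-sided cell $\bfc\subset W$, and let $a$ be the value of Lusztig's $\bfa$-function on it. For $x,y\in\bfc$, let $B_x*B_y$ be obtained from $B_x\otimes_R B_y$ by keeping only the summands $B_z(a)$ with $z\in\bfc$, and then removing the shift. This defines a semisimple monoidal category $\calJ_\bfc$, the \emph{asymptotic Hecke category} \cite{LusTensor}, \cite[\S 18]{LusHecke}.

When $W$ is a finite or affine Weyl group, geometry describes $\calJ_\bfc$ in terms of equivariant vector bundles on finite sets, possibly twisted by a cocycle \cite{BezTensor,BOTensor,BFOTensor,OstExceptional}. The groups that occur are finite or reductive, so they have compact forms. For example, the lowest cell of an affine Weyl group contains the representations of the Langlands dual group. For dihedral groups one finds quantum $SU(2)$ instead \cite{EliTwo}.

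A general Coxeter group has neither a flag variety nor a dual group, and one wants to know how much of the picture survives. The Hodge theory of Schubert varieties does \cite{EWHodge,WilLocal,EWRelative}. So do the cohomology of a Schubert variety and the full faithfulness of hypercohomology, as Patimo showed in \cite{PatHom}. Here we prove that the compact form survives as well.

\begin{introthm}\label{iA}
For every two-sided cell $\bfc$, the multiplicity spaces of $\calJ_\bfc$ carry Euclidean inner products for which the associativity and unit constraints are isometries, and every object has a dual. In particular, the complexification of $\calJ_\bfc$ is a unitary (that is, rigid $C^*$) multitensor category.
\end{introthm}

A simple object of a unitary category has a dimension, which is a real number $\geq 1$. The next result takes the place of Weyl's dimension formula. Choose strictly dominant elements $\rho\in V$ and $\rho^\vee\in V^*$, and let
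\[F(x):=\sum_{y\leq x}(-1)^{\ell(y)}P_{y,x}(1)\,\langle y(\rho),\rho^\vee\rangle^{\bfa(x)},\]
where the $P_{y,x}$ are the Kazhdan--Lusztig polynomials.

\begin{introthm}\label{iB}
Let $x\in W$, and let $d$ and $e$ be the Duflo involutions in the right and in the left cell of $x$. Then $F(x)\neq 0$, and the dimension of $B_x$ in the asymptotic Hecke category is
\[\dim(x)=\left|\frac{F(x)\,F(x^{-1})}{F(d)\,F(e)}\right|^{1/2}.\]
\end{introthm}

It follows that the absolute value of this ratio is the index of a subfactor. Hence it is either at least $4$ or equal to $4\cos^2(\pi/n)$ for some $n\geq 3$ (Corollary \ref{consequences}).

A self-dual irreducible representation of a compact connected Lie group is orthogonal or symplectic according to a parity attached to its highest weight. The same kind of rule holds in every cell.

\begin{introthm}\label{iC}
Let $x\in W$ be an involution. Then the Frobenius--Schur indicator of $B_x$ in the asymptotic Hecke category is $(-1)^{\ell(x)-\bfa(x)}$.
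\end{introthm}

As an illustration, in the $(2,3,m)$ triangle group with $m\geq 5$ we find a symplectic object of dimension $(c-1)(c-2)$, where $c=4\cos^2(\pi/m)$. This is $1$ in type $H_3$, it is $2$ in type $\tilde G_2$, and it exceeds $2$ in the hyperbolic cases (Section \ref{ex1}).

The closest earlier result is due to Elias and Williamson \cite{EWRelative}, who deduced from their relative hard Lefschetz theorem that $\calJ_\bfc$ is rigid and pivotal. We use their idea of comparing the two extreme perverse degrees by means of $\rho^a$, and our positivity comes from their relative Hodge--Riemann relations. The additional points are that the resulting forms are multiplicative, that their signs can be removed coherently, and that the duality constants can be computed exactly. The role of the lowest degree morphism $R\to B_d$ as a unit is familiar from \cite{MMMTZ}. For Weyl groups, sums like $F(x)$ go back to Joseph's work on Goldie ranks \cite{JosGoldie}, and the positivity underlying Theorem \ref{iB} is related to that of special representations \cite{LusSpecial}. Dimensions and centers of the categories $\calJ_\bfc$ are studied in finite types in \cite{ERT,RTCenter}. As far as we know, unitarity was previously available only where $\calJ_\bfc$ had been identified explicitly.

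Our results stop short of such an identification for general $W$. In particular, we do not settle Lusztig's conjecture that every two-sided cell meets a finite parabolic subgroup \cite[13.12]{LusHecke}, and we treat only equal parameters.

\section{Background and notation}

\subsection{Cells}

Let $(W,S)$ be a Coxeter system with $S$ finite. We write $\bfH_x$ for the standard basis of its Hecke algebra over $\bbZ[v,v^{-1}]$, and $b_x=\sum_y h_{y,x}\bfH_y$ for the Kazhdan--Lusztig basis. The normalization is $b_s=\bfH_s+v$, so that $h_{y,x}=v^{\ell(x)-\ell(y)}P_{y,x}(v^{-2})$. Let
\[b_xb_y=\sum_z h_{x,y,z}b_z.\]
All exponents of $v$ in $h_{x,y,z}$ have the parity of $\ell(x)+\ell(y)-\ell(z)$. The cell preorders are oriented so that $h_{x,y,z}\neq 0$ implies $z\leq_R x$ and $z\leq_L y$.

Let $\bfa(z)$ be the largest degree of $h_{x,y,z}$ as $x$ and $y$ vary, and let $\gamma_{x,y}^z$ be the coefficient of $v^{\bfa(z)}$ in $h_{x,y,z}$. These numbers are the structure constants of the asymptotic ring: $t_xt_y=\sum_z\gamma_{x,y}^zt_z$. Let $\Delta(z)$ be the smallest exponent of $v$ in $h_{\eid,z}$. The set of \emph{Duflo involutions} is $\calD=\{z\mid \bfa(z)=\Delta(z)\}$.

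The function $\bfa$ is bounded by a theorem of Chen and Hu \cite{CHBounded}, and $h_{y,x}$ and $h_{x,y,z}$ have non-negative coefficients by \cite{EWHodge}. Therefore Lusztig's properties P1--P15 hold \cite[\S\S 14, 15]{LusHecke}. We use the following consequences.
\begin{itemize}
\item[(C1)] We have $\bfa(z)\leq\Delta(z)$ for all $z$. If $d\in\calD$, then $d^2=\eid$ and $v^{\bfa(d)}$ has coefficient $1$ in $h_{\eid,d}$. In particular $\ell(d)\equiv\bfa(d)\pmod 2$.
\item[(C2)] If $z\leq_{LR}x$ then $\bfa(z)\geq\bfa(x)$, with equality only if $z\sim_{LR}x$. The same holds for $\leq_L$ and $\leq_R$. Moreover $x^{-1}\sim_{LR}x$.
\item[(C3)] If $\gamma_{x,y}^z\neq 0$, then $x\sim_L y^{-1}$, $z\sim_R x$ and $z\sim_L y$.
\item[(C4)] The right cell of $x$ contains exactly one Duflo involution $d(x)$, and $t_{d(x)}t_x=t_x=t_xt_{d(x^{-1})}$. For $d\in\calD$, the number $\gamma_{x,x^{-1}}^d$ is $1$ if $d=d(x)$ and $0$ otherwise.
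\end{itemize}

\subsection{Soergel bimodules}

We work with the realization used in \cite{EWHodge}. Thus $V$ is a real vector space with linearly independent roots $\alpha_s\in V$ and linearly independent coroots $\alpha_s^\vee\in V^*$ such that $\alpha_s^\vee(\alpha_t)=-2\cos(\pi/m_{st})$, and $V$ has minimal dimension subject to this. We fix $\rho\in V$ and $\rho^\vee\in V^*$ with $\alpha_s^\vee(\rho)>0$ and $\rho^\vee(\alpha_s)>0$ for all $s\in S$. The ring $R=\Sym(V)$ is graded with $V$ in degree $2$.

Let $\sbim$ be the category of Soergel bimodules. Tensor products over $R$ are written by juxtaposition, and $\Hom^k(B,B')=\Hom(B,B'(k))$ is the space of morphisms of degree $k$. For $f\in R$, we also write $f$ for the endomorphism $b\otimes b'\mapsto bf\otimes b'$ of a product $BB'$.

By Soergel's hom formula \cite{SoeKL} and Soergel's conjecture \cite{EWHodge} we have
\begin{equation}\label{hom}
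\Hom^k(B_x,B_y)=0\ \text{ for }k<0,\qquad \dim_\bbR\Hom^0(B_x,B_y)=\delta_{x,y},
\end{equation}
and $\Hom^\bullet(R,B_z)$ is a free $R$-module of graded rank $h_{\eid,z}$. The multiplicity of $B_z(j)$ in $B_xB_y$ is the coefficient of $v^j$ in $h_{x,y,z}$. We identify $\End^0(B_x)$ with $\bbR$.

The category $\sbim$ is pivotal \cite{EWSoergel}. The bimodule $B_s$ is self-dual. On $B_sB_s=R\otimes_{R^s}R\otimes_{R^s}R(2)$, the cup and the cap are
\begin{equation}\label{cupcap}
1\mapsto \tfrac12(\alpha_s\otimes 1\otimes 1+1\otimes 1\otimes\alpha_s),\qquad g\otimes f\otimes h\mapsto g\,\frac{f-s(f)}{\alpha_s}\,h,
\end{equation}
and morphisms of all degrees are cyclic with respect to these maps. The dual of $B_x$ is $B_{x^{-1}}$.

\begin{definition}
A \emph{duality pair} for $x$ consists of morphisms $\eta:R\to B_xB_{x^{-1}}$ and $\tau:B_{x^{-1}}B_x\to R$ of degree $0$ such that $(1\otimes\tau)(\eta\otimes 1)=1$ and $(\tau\otimes 1)(1\otimes\eta)=1$.
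\end{definition}

By \eqref{hom}, a duality pair is unique up to replacing $(\eta,\tau)$ by $(c\eta,c^{-1}\tau)$ with $c\in\bbR^\times$. The pivotal structure attaches to a duality pair $(\eta,\tau)$ for $x$ a duality pair $(\eta',\tau')$ for $x^{-1}$. Define an operator on $R$ by
\[\calO_x:=\sum_{y\leq x}(-1)^{\ell(y)}P_{y,x}(1)\,y.\]
Then $F(x)$ is the value of the polynomial $\calO_x(\rho^{\bfa(x)})$ at $\rho^\vee$.

\begin{lemma}\label{circle}
For $f\in R$ we have $\tau'f\eta=\calO_x(f)$ and $\tau f\eta'=\calO_{x^{-1}}(f)$ in $\End^\bullet(R)=R$.
\end{lemma}
\begin{proof}
For $B\in\sbim$ let $\calO_B(f)\in R$ be the pivotal trace of right multiplication by $f$ on $B$. In diagrams, this is a circle labeled $B$ with $f$ inside. The operator $\calO_B$ depends only on the isomorphism class of $B$ up to shift. It is additive in $B$, and $\calO_{BB'}=\calO_B\calO_{B'}$ because circles nest. So $[B]\mapsto\calO_B$ is a representation of the Hecke algebra in which $v$ acts as $1$. By \eqref{cupcap} we have $\calO_{B_s}=1-s$. Hence $\bfH_y$ acts as $(-1)^{\ell(y)}y$ and $\calO_{B_x}=\calO_x$. The two composites in the statement are $\calO_{B_x}(f)$ and $\calO_{B_{x^{-1}}}(f)$.
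\end{proof}

\subsection{Invariant forms and Hodge theory}

An \emph{invariant form} on $B\in\sbim$ is a symmetric graded $R$-valued bilinear form such that $\langle fb,c\rangle=\langle b,fc\rangle$ and $\langle bf,c\rangle=\langle b,c\rangle f$ for $f\in R$. Each $B_x$ has a non-degenerate invariant form, its \emph{intersection form}, which is well defined up to a positive scalar \cite[\S 3]{EWHodge}. We fix one for each $x$, taking the multiplication on $B_\eid=R$. Non-degenerate invariant forms on $B$ and $B'$ induce one on $BB'$ by
\[\langle b\otimes b',c\otimes c'\rangle=\langle\langle b,c\rangle b',c'\rangle.\]

A morphism $\phi$ between products of the $B_x$ therefore has an adjoint $\phi^*$ of the same degree. It is immediate from the last formula that $(\phi\otimes\psi)^*=\phi^*\otimes\psi^*$, and that multiplication by $f\in R$ between two tensor factors is self-adjoint. In particular, if $(\eta,\tau)$ is a duality pair for $x$, then $(\tau^*,\eta^*)$ is a duality pair for $x^{-1}$.

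We need two results from Hodge theory. The first is the special case of the relative Hodge--Riemann relations that concerns the lowest perverse degree in which $B_z$ occurs. In this degree every class is primitive.

\begin{theorem}[{\cite{EWRelative}}]\label{RHR}
Let $x,y,z\in W$ and $i\geq 0$, and assume that $B_z(j)$ is not a summand of $B_xB_y$ for any $j>i$. Let $f_1,\ldots,f_n\in\Hom^{-i}(B_z,B_xB_y)$ be the inclusions of the summands isomorphic to $B_z(i)$ in a decomposition of $B_xB_y$. Then the real symmetric matrix $(f_k^*\rho^if_l)_{k,l}$ is definite, of sign $(-1)^{(\ell(x)+\ell(y)-\ell(z)-i)/2}$.
\end{theorem}

The second is the local hard Lefschetz theorem at the identity. Let $\zeta$ be a variable of degree $2$, and let $R\to\bbR[\zeta]$ send $\lambda\in V$ to $\langle\lambda,\rho^\vee\rangle\zeta$.

\begin{theorem}[{\cite{WilLocal}}]\label{localHL}
Let $w\in W$, let $K=\bbR[\zeta]\otimes_R\Hom^\bullet(R,B_w)$, and let $K^*$ be its dual over $\bbR[\zeta]$. The map $K\to K^*$ induced by the pairing $(f,g)\mapsto f^*g$ is injective. If $H$ is its cokernel, then $\zeta^j:H^{-1-j}\to H^{-1+j}$ is an isomorphism for all $j\geq 0$.
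\end{theorem}

\section{Unitarity}

From now on we fix a two-sided cell $\bfc$ and write $a$ for the value of $\bfa$ on $\bfc$.

\subsection{Multiplicity spaces}

The sums of shifts of the $B_x$ with $x\leq_{LR}\bfc$ form a tensor ideal in $\sbim$, and so do those with $x<_{LR}\bfc$. Let $\calS_\bfc$ be the quotient of the first ideal by the morphisms which factor through the second. Adjoints and tensor products descend to $\calS_\bfc$, and \eqref{hom} still holds there for $x,y\in\bfc$. For $x_1,\ldots,x_n,z\in\bfc$ we set
\[M(x_1,\ldots,x_n;z):=\Hom^{-(n-1)a}_{\calS_\bfc}(B_z,B_{x_1}\cdots B_{x_n}).\]

In $\calS_\bfc$ the product $B_{x_1}\cdots B_{x_n}$ is a sum of objects $B_z(j)$ with $z\in\bfc$ and $j\leq(n-1)a$, by induction on $n$. Hence, by \eqref{hom}, $M(x_1,\ldots,x_n;z)$ is the multiplicity space of $B_z((n-1)a)$. In particular $\dim_\bbR M(x,y;z)=\gamma_{x,y}^z$.

\begin{lemma}\label{assoc}
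For $x,y,w,z\in\bfc$ the maps
\begin{align*}
\bigoplus_{u\in\bfc}M(x,y;u)\otimes M(u,w;z)&\to M(x,y,w;z),& f\otimes g&\mapsto(f\otimes 1)g,\\
\bigoplus_{u\in\bfc}M(y,w;u)\otimes M(x,u;z)&\to M(x,y,w;z),& f\otimes g&\mapsto(1\otimes f)g
\end{align*}
are isomorphisms.
\end{lemma}
\begin{proof}
In $\calS_\bfc$ we have $B_xB_y\cong\left(\bigoplus_uM(x,y;u)\otimes B_u(a)\right)\oplus N$, where all shifts in $N$ are smaller than $a$. All shifts in $NB_w$ are then smaller than $2a$, so $NB_w$ does not contribute to $M(x,y,w;z)$. This proves the first statement, and the second is symmetric.
\end{proof}

We can now recall Lusztig's construction. The objects of $\calJ_\bfc$ are the sums $\bigoplus_{x\in\bfc}U_x\otimes B_x$, where $\bigoplus_x U_x$ is a finite-dimensional real vector space. Morphisms are families of linear maps between the $U_x$. The product is the bilinear extension of
\[B_x*B_y:=\bigoplus_{z\in\bfc}M(x,y;z)\otimes B_z.\]
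The associativity constraint is the first isomorphism of Lemma \ref{assoc} followed by the inverse of the second. The pentagon axiom holds because, by the same argument, composition identifies the multiplicity spaces of all five bracketings of a fourfold product with $M(x_1,x_2,x_3,x_4;z)$.

As we will see, the unit is $\bigoplus_{d\in\calD\cap\bfc}B_d$. This sum may be infinite, but only finitely many summands act non-trivially on a given object. In that case one should read ``multitensor category'' as ``$2$-category with set of objects $\calD\cap\bfc$''.

\subsection{Lefschetz forms}

Let $\rho_i$ be multiplication by $\rho$ between the $i$-th and the $(i+1)$-st factor of $B_{x_1}\cdots B_{x_n}$. These operators are self-adjoint and commute with each other.

\begin{definition}
For $f,g\in M(x_1,\ldots,x_n;z)$ we set
\begin{align*}
(f,g)&:=f^*\rho_1^a\cdots\rho_{n-1}^a\,g\ \in\End^0(B_z)=\bbR,\\
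(f,g)_+&:=(-1)^{\frac12(\ell(x_1)+\cdots+\ell(x_n)-\ell(z)-(n-1)a)}\,(f,g).
\end{align*}
\end{definition}

Both forms are symmetric. The exponent is an integer whenever the space is non-zero.

\begin{prop}\label{isometry}
The form $(-,-)_+$ on $M(x,y;z)$ is positive definite. Both maps in Lemma \ref{assoc} are isometries for $(-,-)$ and for $(-,-)_+$, where the source is the orthogonal sum of the tensor products.
\end{prop}
\begin{proof}
Since $a=\bfa(z)$, Theorem \ref{RHR} applies with $i=a$. The maps $f_k$ there form a basis of $M(x,y;z)$, which proves the first statement.

Let $f\in M(x,y;u)$, $g\in M(u,w;z)$, $f'\in M(x,y;u')$ and $g'\in M(u',w;z)$. Since $f'$ is a morphism of bimodules, we have $\rho_2(f'\otimes 1)=(f'\otimes 1)\rho$. Therefore
\[\big((f\otimes 1)g,(f'\otimes 1)g'\big)=g^*(f^*\otimes 1)\rho_1^a\rho_2^a(f'\otimes 1)g'=g^*\big((f^*\rho^af')\otimes 1\big)\rho^ag'.\]
The morphism $f^*\rho^af':B_{u'}\to B_u$ has degree $0$. By \eqref{hom} the expression vanishes if $u\neq u'$, and it equals $(f,f')(g,g')$ if $u=u'$. So the first map is an isometry for $(-,-)$. It is an isometry for $(-,-)_+$ because
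\[\frac{\ell(x)+\ell(y)-\ell(u)-a}{2}+\frac{\ell(u)+\ell(w)-\ell(z)-a}{2}=\frac{\ell(x)+\ell(y)+\ell(w)-\ell(z)-2a}{2}.\]
For the second map we argue in the same way, using $\rho_1(1\otimes f')=(1\otimes f')\rho$.
\end{proof}

We now let the $U_x$ be Euclidean spaces, and equip $M(x,y;z)$ with $(-,-)_+$. Transposition defines an operation $\phi\mapsto\phi^\dagger$ on the morphisms of $\calJ_\bfc$. It satisfies $(\phi*\psi)^\dagger=\phi^\dagger*\psi^\dagger$ by construction, and the associativity constraint is orthogonal by Proposition \ref{isometry}. It remains to deal with units and duals.

\subsection{Units}

For $d\in\calD\cap\bfc$ the space $\Hom^a(R,B_d)$ is one-dimensional by (C1). Let $\eps_d$ be a generator.

\begin{lemma}\label{factor}
Let $x\in\bfc$ and $d=d(x)$. Every non-zero morphism $\eta:R\to B_xB_{x^{-1}}$ of degree $0$ in $\sbim$ can be written as $\eta=u\eps_d$, where $u\in\Hom^{-a}(B_d,B_xB_{x^{-1}})$ is the inclusion of a summand. The image of $u$ spans $M(x,x^{-1};d)$.
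\end{lemma}
\begin{proof}
Decompose $B_xB_{x^{-1}}$, and suppose that $\eta$ has a non-zero component in a summand $B_z(j)$. Then $j\geq\Delta(z)$ by the hom formula, and $j\leq\bfa(z)$ by the definition of $\bfa$. By (C1) we get $z\in\calD$ and $j=\bfa(z)$, so $\gamma_{x,x^{-1}}^z\neq 0$. By (C4) we have $z=d$, and there is only one such summand. The component of $\eta$ in it is a multiple of $\eps_d$.
\end{proof}

The following notation is used for the rest of the paper. Given $x\in\bfc$, we put $d=d(x)$ and $e=d(x^{-1})$, choose a duality pair $(\eta,\tau)$ for $x$, and use Lemma \ref{factor} to write
\begin{equation}\label{uu}
\eta=u\,\eps_d,\qquad\tau^*=\bar u\,\eps_e.
\end{equation}
Thus $u$ spans $M(x,x^{-1};d)$ and $\bar u$ spans $M(x^{-1},x;e)$. We define
\begin{equation}\label{lr}
l_x:=(u^*\otimes 1)(1\otimes\tau^*)\in M(d,x;x),\qquad r_x:=(1\otimes\bar u^*)(\eta\otimes 1)\in M(x,e;x).
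\end{equation}
The identity $(1\otimes\tau)(\eta\otimes 1)=1$ and its adjoint give
\begin{equation}\label{counit}
(\eps_d^*\otimes 1)\,l_x=1,\qquad(1\otimes\eps_e^*)\,r_x=1.
\end{equation}
By (C4) we have $B_d*B_x\cong B_x\cong B_x*B_e$. So $l_x$ and $r_x$ define isomorphisms $B_x\to B_d*B_x$ and $B_x\to B_x*B_e$, and they are determined by \eqref{counit}. By (C3), the product of $B_x$ with any other Duflo involution on the respective side is zero.

\begin{lemma}\label{triangle}
Let $x,y,z\in\bfc$ with $d(x^{-1})=d(y)=e$. Then
\[(r_x\otimes 1)f=(1\otimes l_y)f\qquad\text{for all }f\in M(x,y;z).\]
Moreover, $(r_x,r_x)=(l_y,l_y)$. This number $\lambda_e$ depends only on $e$ and $\eps_e$, and it is non-zero.
\end{lemma}
\begin{proof}
By Lemma \ref{assoc}, the maps $f\mapsto(r_x\otimes 1)f$ and $f\mapsto(1\otimes l_y)f$ are isomorphisms from $M(x,y;z)$ to $M(x,e,y;z)$. By \eqref{counit}, composition with $1\otimes\eps_e^*\otimes 1$ is a left inverse of both. Hence they are equal.

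Proposition \ref{isometry} now gives $(r_x,r_x)(f,f)=(l_y,l_y)(f,f)$. So $(r_x,r_x)=(l_y,l_y)$ whenever $B_x*B_y\neq 0$. Applying this to the pairs $(x,e)$, $(e,e)$ and $(e,y)$, we get
\[(r_x,r_x)=(l_e,l_e)=(r_e,r_e)=(l_y,l_y).\]
This number is non-zero because the forms are definite.
\end{proof}

The first statement of the lemma is the triangle axiom, so $l$ and $r$ are unit constraints. Multiplying $\eps_e$ by $c\in\bbR^\times$ multiplies $\lambda_e$ by $c^{-2}$. We normalize each $\eps_e$ so that
\begin{equation}\label{normal}
\lambda_e=\pm 1.
\end{equation}
Then $(l_x,l_x)_+=(r_x,r_x)_+=1$ for all $x\in\bfc$, that is, the unit constraints are isometries.

\subsection{Duals}

We regard $u$ and $\bar u$ as morphisms $B_d\to B_x*B_{x^{-1}}$ and $B_e\to B_{x^{-1}}*B_x$ in $\calJ_\bfc$, and we omit the associativity and unit constraints from the notation.

\begin{prop}\label{zigzag}
In $\calJ_\bfc$ we have
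\[(1*\bar u^\dagger)(u*1)=(-1)^{\ell(x)-a}\lambda_d\lambda_e\cdot 1_{B_x},\qquad(1*u^\dagger)(\bar u*1)=(-1)^{\ell(x)-a}\lambda_d\lambda_e\cdot 1_{B_{x^{-1}}}.\]
\end{prop}
\begin{proof}
Since all the constraints are isometries, the first composite is the inner product
\[\big((1\otimes\bar u)r_x,\,(u\otimes 1)l_x\big)_+\]
in $M(x,x^{-1},x;x)$. On this space $(-,-)_+=(-1)^{\ell(x)-a}(-,-)$. Using $(1\otimes\bar u^*)\rho_1=\rho\,(1\otimes\bar u^*)$ we find
\[\big((1\otimes\bar u)r_x,(u\otimes 1)l_x\big)=r_x^*\rho^ag=(r_x,g),\qquad\text{where}\quad g:=(1\otimes\bar u^*)\rho_2^a(u\otimes 1)l_x.\]
The morphism $g:B_x\to B_xB_e$ has degree $-a$, so $g=\kappa r_x$ in $\calS_\bfc$ for some $\kappa\in\bbR$. We have $\eps_e^*\bar u^*=\tau$ by \eqref{uu}, and $l_x^*=(1\otimes\tau)(u\otimes 1)$ by \eqref{lr}. Together with \eqref{counit} this yields
\[\kappa=(1\otimes\eps_e^*)g=(1\otimes\tau)(u\otimes 1)\rho^al_x=l_x^*\rho^al_x=\lambda_d.\]
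Hence $(r_x,g)=\lambda_d\lambda_e$, which proves the first identity. The second is the first one for $x^{-1}$ and the duality pair $(\tau^*,\eta^*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iA}]
We have seen that the associativity and unit constraints are isometries for $(-,-)_+$. By \eqref{normal} the scalar in Proposition \ref{zigzag} is $\pm 1$. After multiplying $\bar u$ by this sign, the two identities and their transposes say that $B_{x^{-1}}$ is a left and a right dual of $B_x$. Extending scalars replaces Euclidean spaces by Hilbert spaces and orthogonal maps by unitary ones, so we obtain a rigid $C^*$-category.
\end{proof}

\section{Dimensions and indicators}

\subsection{The dimension formula}

Let $X$ be a simple object of a unitary category, with dual $\bar X$. Suppose that $u:\mathbf 1\to X*\bar X$ and $\bar u:\mathbf 1\to\bar X*X$ make both composites in Proposition \ref{zigzag} equal to the identity. Then the \emph{dimension} of $X$ is $\|u\|\cdot\|\bar u\|$ \cite{LRDimension}. In our case, writing $\dim(x)$ for the dimension of $B_x$, we get
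\begin{equation}\label{dimuu}
\dim(x)^2=\big|(u,u)\,(\bar u,\bar u)\big|.
\end{equation}
To evaluate this we close up $u$ and $\bar u$ in $\sbim$. Let $p_d:=\eps_d^*\eps_d\in\Sym^a(V)$.

\begin{lemma}\label{pd}
We have $p_d(\rho^\vee)\neq 0$ for all $d\in\calD\cap\bfc$.
\end{lemma}
\begin{proof}
We apply Theorem \ref{localHL} with $w=d$. By (C1) and parity, $K$ has a basis consisting of $\eps_d$ and of elements of degree $\geq a+2$. The dual basis of $K^*$ consists of the element dual to $\eps_d$ and of elements of degree $\leq -a-2$.

Assume that $p_d(\rho^\vee)=0$. Then the image of $\eps_d$ in $K^*$ involves only the latter basis elements. As it has degree $a$, it equals $\zeta^{a+1}k$ for some $k\in K^*$ of degree $-a-2$. The class of $k$ in $H^{-a-2}$ is killed by $\zeta^{a+1}$, so it is zero. Since $K$ vanishes in negative degrees, $k=0$. This contradicts the injectivity of $K\to K^*$.
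\end{proof}

\begin{lemma}\label{closing}
For $x\in\bfc$, the operator $\calO_x$ vanishes on $\Sym^j(V)$ for $j<a$. Moreover, there exists $c\in\bbR^\times$ such that
\[(u,u)\,p_d=c\,\calO_x(\rho^a),\qquad(\bar u,\bar u)\,p_e=c^{-1}\calO_{x^{-1}}(\rho^a).\]
\end{lemma}
\begin{proof}
Both $(\tau^*,\eta^*)$ and $(\eta',\tau')$ are duality pairs for $x^{-1}$. So $\eta^*=c\tau'$ and $\tau^*=c^{-1}\eta'$ for some $c\in\bbR^\times$. By Lemma \ref{circle} and \eqref{uu}, for $f\in\Sym^j(V)$ we have in $\sbim$
\[c\,\calO_x(f)=\eta^*f\eta=\eps_d^*(u^*fu)\eps_d,\qquad c^{-1}\calO_{x^{-1}}(f)=\tau f\tau^*=\eps_e^*(\bar u^*f\bar u)\eps_e.\]
The endomorphism $u^*fu$ of $B_d$ has degree $2j-2a$. It vanishes for $j<a$ by \eqref{hom}, and it is the scalar $(u,u)$ for $f=\rho^a$. The same applies to $\bar u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iB}]
Evaluate the identities of Lemma \ref{closing} at $\rho^\vee$. Since $(u,u)\neq 0$, Lemma \ref{pd} shows that $F(x)\neq 0$. Multiplying the two identities and using \eqref{dimuu}, we obtain
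\[\dim(x)^2\,\big|p_d(\rho^\vee)\,p_e(\rho^\vee)\big|=\big|F(x)F(x^{-1})\big|.\]
The units $B_d$ and $B_e$ have dimension $1$. So the same equation for $d$ and for $e$ gives $|p_d(\rho^\vee)|=|F(d)|$ and $|p_e(\rho^\vee)|=|F(e)|$.
\end{proof}

\begin{cor}\label{consequences}
Let $\dim(x)$ be given by the formula in Theorem \ref{iB}.
\begin{enumerate}
\item If $x\sim_L y^{-1}$, then $\dim(x)\dim(y)=\sum_z\gamma_{x,y}^z\dim(z)$. We have $\dim(x)=1$ if and only if $t_xt_{x^{-1}}=t_{d(x)}$.
\item The number $\dim(x)^2$ is the index of a subfactor of type $\mathrm{II}_1$. In particular it belongs to $\{4\cos^2(\pi/n)\mid n\geq 3\}\cup[4,\infty)$.
\item Let $\Gamma$ be a left cell such that $\Gamma\cap\Gamma^{-1}$ is finite. After complexification, the $B_x$ with $x\in\Gamma\cap\Gamma^{-1}$ span a unitary fusion category. Its Frobenius--Perron dimensions are the numbers $\dim(x)$, and its Drinfeld center is a unitary modular category.
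\end{enumerate}
\end{cor}
\begin{proof}
In a unitary category the dimension is additive and multiplicative, and it is at least $1$ on simple objects \cite{LRDimension}. This gives (1). The endomorphism algebras of the alternating products of $B_x$ and $B_{x^{-1}}$ form a standard lattice of index $\dim(x)^2$, so (2) follows from the theorems of Popa \cite{PopAxiom} and Jones \cite{JonIndex}. For (3), the Frobenius--Perron dimension is the only character of a fusion ring which is positive on the basis, and the statement on the center is \cite{MueDouble}.
\end{proof}

\subsection{Frobenius--Schur indicators}

Let $X$ be a self-dual simple object of a unitary category, and let $u:\mathbf 1\to X*X$ be non-zero. Then $(1*u^\dagger)(u*1)$ is a non-zero real scalar whose sign does not depend on $u$. This sign is the \emph{Frobenius--Schur indicator} of $X$. We call $X$ \emph{orthogonal} if it is $+1$ and \emph{symplectic} if it is $-1$. We first show that the analogous sign in $\sbim$ is always positive.

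\begin{lemma}\label{sigma}
Let $x$ be an involution and let $(\eta,\tau)$ be a duality pair for $x$. Then $\tau^*=\sigma\eta$ with $\sigma>0$.
\end{lemma}
\begin{proof}
The space $\Hom^0(R,B_xB_x)\cong\End^0(B_x)$ is one-dimensional. So $\tau^*=\sigma\eta$ for some $\sigma\in\bbR^\times$, and
\[(1\otimes\eta^*)(\eta\otimes 1)=\sigma^{-1}.\]

We compute this scalar over the fraction field $Q$ of $R$. There is a decomposition $B_x\otimes_RQ=\bigoplus_{y\leq x}B^y$, where $fb=b\,y^{-1}(f)$ for $b\in B^y$ and $f\in R$. It is orthogonal for the intersection form, because $W$ acts faithfully on $V$. The summand $B^x$ is one-dimensional. Let $b$ be a generator of it and put $n=\langle b,b\rangle\in Q$.

The element $\eta(1)$ lies in $\bigoplus_yB^y\otimes B^{y^{-1}}$, and $\eta^*=\langle-,\eta(1)\rangle$ vanishes on $B^y\otimes B^z$ unless $yz=\eid$. Hence only the component of $\eta(1)$ in $B^x\otimes B^x$ contributes to $(1\otimes\eta^*)(\eta(1)\otimes b)$. Write this component as $(b\otimes b)g$ with $g\in Q$. Then
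\[(b\otimes b)g\otimes b=b\otimes(b\otimes b)\,x(g),\qquad\eta^*(b\otimes b)=\langle nb,b\rangle g=x(n)\,n\,g.\]
Therefore $\sigma^{-1}=h\,x(h)$, where $h=ng$.

Write $h=p/q$ with $p,q\in R$ coprime, so that $p\,x(p)=\sigma^{-1}q\,x(q)$. Then $p$ divides $x(q)$. Also $q$ divides $x(p)$, that is, $x(q)$ divides $p$. Thus $p=k\,x(q)$ with $k\in\bbR^\times$, and $\sigma^{-1}=k^2>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iC}]
Since $x$ is an involution we have $d=e$, so $\lambda_d\lambda_e=1$. By Lemma \ref{sigma} we can take $\bar u=\sigma u$ in \eqref{uu}, with $\sigma>0$. Proposition \ref{zigzag} then gives $(1*u^\dagger)(u*1)=(-1)^{\ell(x)-a}\sigma^{-1}$.
\end{proof}

\begin{cor}\label{semion}
Let $x\notin\calD$ be an involution with $t_x^2=t_d$. Then $B_d$ and $B_x$ span a category of $\bbZ/2$-graded vector spaces, whose associator is non-trivial if and only if $\ell(x)-\bfa(x)$ is odd.
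\end{cor}
\begin{proof}
The class of a normalized $3$-cocycle on $\bbZ/2$ is determined by its value on $(1,1,1)$, and this value is the indicator of the non-trivial simple object.
\end{proof}

\begin{remark}
A non-trivial associator of this kind was found by Ostrik for the exceptional cells in types $E_7$ and $E_8$ \cite{OstExceptional}. Corollary \ref{semion} gives a criterion which is valid in every Coxeter group.
\end{remark}

\section{Examples}

In both examples $d$ is the longest element of a finite parabolic subgroup $W_I$, and $x$ is the longest element of a double coset $W_IrW_I$ with $r\in S\setminus I$. Then $d\in\calD$, $\bfa(d)=\ell(d)$, and $x$ is an involution with $x\leq_Ld$. The operator $\calO_d$ is the antisymmetrizer of $W_I$. It maps $\Sym^{\ell(d)}(V)$ onto the line spanned by the product $\pi_I$ of the positive roots of $W_I$. In this degree it kills the ideal generated by the $W_I$-invariants of positive degree.

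We will find a number $\kappa$ such that $\calO_x=\kappa\,\calO_d$ on $\Sym^{\ell(d)}(V)$. If $\kappa\neq 0$, then $\bfa(x)\leq\ell(d)$ by Lemma \ref{closing}. So $x\sim_Ld$ by (C2), and $\dim(x)=|\kappa|$ by Theorem \ref{iB}.

\subsection{Triangle groups}\label{ex1}

Let $S=\{r,s,t\}$ with $m_{rs}=m\geq 3$, $m_{st}=3$ and $m_{rt}=2$. Let $I=\{s,t\}$ and $c=4\cos^2(\pi/m)$. Then $\ell(d)=3$ and $\ell(x)=6$. With $[2]=v+v^{-1}$ we have
\[b_db_rb_d=[2]\Big(\sum_{y\in W_IrW_I}v^{\ell(x)-\ell(y)}\bfH_y+(v^{-1}+v+v^3)b_d\Big)=[2]\big(b_x+[2]b_d\big).\]
Since $\calO_d^2=6\,\calO_d$, this gives $\calO_x=\calO_d-\frac12\calO_d\,r\,\calO_d$.

Write $\alpha_s=x_1-x_2$ and $\alpha_t=x_2-x_3$ with $x_1+x_2+x_3=0$. Modulo the ideal generated by the $W_I$-invariants of positive degree we have $r(\alpha_s)\equiv\alpha_s-cx_1$ and $x_2x_3\equiv x_1^2$. Hence
\[r(\pi_I)\equiv\big((1-c)x_1-x_2\big)\big((1-c)x_1-x_3\big)\alpha_t\equiv(c^2-3c+3)\,x_1^2\alpha_t\equiv\tfrac13(c^2-3c+3)\,\pi_I.\]
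Therefore $\kappa=1-(c^2-3c+3)=-(c-1)(c-2)$.

For $m=3$ and $m=4$ we get $\kappa=0$, so $\bfa(x)>3$ by Theorem \ref{iB}. For $m\geq 5$ the element $x$ lies in the cell of $d$, and $B_x$ is a symplectic object of dimension $(c-1)(c-2)$. In type $H_3$ the dimension is $1$, so Corollary \ref{semion} yields a non-trivial associator. In type $\tilde G_2$ it is $2$, as for the standard representation of $SU(2)$. For $m=7$ it is approximately $2.802$, and for $m=\infty$ it is $6$.

\subsection{Star-shaped diagrams}

Let $S=\{r,s_1,\ldots,s_k\}$, where the $s_i$ commute with each other and $m_{rs_i}=3$. Let $I=\{s_1,\ldots,s_k\}$, so that $\ell(d)=k$ and $\ell(x)=2k+1$. We have
\[b_db_rb_d=\sum_{y\in W_IrW_I}v^{\ell(x)-\ell(y)}\bfH_y+v\,[2]^k\,b_d.\]
To obtain $b_x$, we subtract from $v[2]^k$ the bar-invariant Laurent polynomial for which the difference lies in $v\bbZ[v]$. The value of this difference at $v=1$ telescopes to $\binom{k}{\lfloor k/2\rfloor}$. Hence
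\[\calO_x=\binom{k}{\lfloor k/2\rfloor}\calO_d-\calO_d\,r\,\calO_d.\]

For linear forms $\lambda_1,\ldots,\lambda_k$ we have $\calO_d(\lambda_1\cdots\lambda_k)=\per\big(\alpha_{s_j}^\vee(\lambda_i)\big)\,\pi_I$, where $\per$ is the permanent. Since $\alpha_{s_j}^\vee(r(\alpha_{s_i}))=2\delta_{i,j}-1$, we obtain
\[\kappa=\binom{k}{\lfloor k/2\rfloor}-\sum_{j=0}^k(-1)^j\binom kj\,j!\;2^{k-j}.\]
For $k=2,3,4,5,6$ this equals $0,\,1,\,-2,\,18,\,-92$. Thus $B_x$ is an orthogonal invertible object in type $D_4$, and a symplectic object of dimension $2$ in type $\tilde D_4$. In the next two groups, which are of indefinite type, it is orthogonal of dimension $18$ and symplectic of dimension $92$.

\end{document}
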